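# THE GROMOV–VASERSTEIN PROBLEM FOR SEMISIMPLE GROUPS AND VECTOR BUNDLES, WITH THE OPTIMAL NUMBER OF FACTORS

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

Every matrix in $SL_n(\mathbb C)$ is a product of lower and upper unitriangular matrices. Gromov [Gro, 3.5.G] asked whether the factors can be chosen to depend holomorphically on parameters when the matrix does, and he called this the **Vaserstein problem**. A map with such a factorization must be null-homotopic. For continuous maps the converse was proved by Vaserstein [V], and for holomorphic maps from Stein spaces by Ivarsson and Kutzschebauch [IK1]. The symplectic groups were treated by Ivarsson, Kutzschebauch and Løw [IKL] and by Schott [Sc]. For automorphisms of vector bundles, the continuous problem was solved by Hultgren and Wold [HW], and the holomorphic problem in rank two by Ionita and Kutzschebauch [IoK].

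Much less is known about the number of factors. For $SL_2(\mathbb C)$ it equals four in dimension one and five in dimension two [IK2]. Huang, Kutzschebauch and Schott [HKS] used the rank reduction of Tavgen [T] to carry such bounds over to higher rank. To our knowledge three questions have remained open: the case of the orthogonal and exceptional groups, the case of bundles of rank at least three, and the optimal number of factors in dimension at least three.

In this paper we answer all three. On an irreducible Stein space of dimension $d$, every null-homotopic holomorphic map to a complex semisimple group is a product of $d+3$ unitriangular factors (Theorem 1.1). For $SL_2(\mathbb C)$ this number is optimal in every dimension (Theorem 1.2). Unipotent factorization also holds for bundles of any rank (Theorem 1.3).

One of our tools is Forstnerič's Oka principle for **ramified mappings** [F1]. If a section is already holomorphic near a subvariety, then sprays are needed only off that subvariety, and the map may degenerate arbitrarily over it. This principle was also used in [IoK]. We apply it to a space of factorizations which ramifies over the singularities of the source and over the zeros of a function prescribed to divide all the factors. A similar order of work, first over an exceptional hypersurface and then over its complement, appears in the proof of the bound $d+3$.

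## 1. The results.

Complex spaces are reduced and of finite dimension. Let $G$ be a connected complex semisimple Lie group, $T$ a maximal torus, and $U^-,U^+$ the unipotent radicals of two opposite Borel subgroups containing $T$. In $SL_2=SL_2(\mathbb C)$ these consist of the matrices
$$L(z)=\begin{pmatrix}1&0\\ z&1\end{pmatrix},\qquad U(z)=\begin{pmatrix}1&z\\ 0&1\end{pmatrix}.$$

**1.1 Theorem. (Unitriangular factorization)** *Let $X$ be an irreducible Stein space of dimension $d\ge1$. Every null-homotopic holomorphic map $f\colon X\to G$ is a product*
$$f=u_1u_2\cdots u_{d+3}$$
*of holomorphic maps, where $u_j$ takes values in $U^-$ for odd $j$ and in $U^+$ for even $j$. If $X$ is reducible, the same holds with $d+4$ factors.*

**1.2 Theorem. (Optimality)** *For each $d\ge1$ there are a connected Stein manifold $X$ of dimension $d$ and a null-homotopic holomorphic map $X\to SL_2$ which is not a product of $d+2$ holomorphic maps, each with values in $U^-$ or in $U^+$. For $d\ne2$ it is not even a product of $d+2$ such continuous maps.*

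For a holomorphic vector bundle $E\to X$ of rank $r$, let $SL(E)$ be the bundle of fiber automorphisms of determinant one. A section $u$ of $SL(E)$ is **unipotent** if $(u-1)^r=0$.

**1.3 Theorem. (Vector bundles)** *Let $E$ be a holomorphic vector bundle of rank $r$ on a Stein space of dimension $d$. A holomorphic section of $SL(E)$ is a product of unipotent holomorphic sections if and only if it is homotopic to the identity through continuous sections. The number of factors can be bounded in terms of $d$ and $r$.*

*Remarks.* 1. Theorem 1.1 applies to every holomorphic map $\mathbb C^d\to G$. Together with Grauert's Oka principle it shows that the quotient of $\mathcal O(X,G)$ by its elementary subgroup is the group $[X,G]$ of homotopy classes.

2. For every nontrivial $G$, the number of factors needed grows linearly with $d$; see the end of section 5.

*Open problem:* What is the optimal number of factors for a given group of rank at least two?

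A submersion $h\colon Z\to X$ of complex manifolds will be called **elliptic** if it has a **dominating spray**. By this we mean a holomorphic map $s\colon Z\times\mathbb C^N\to Z$ such that $s(z,0)=z$, $h(s(z,t))=h(z)$, and $\partial_ts(z,0)$ maps onto $\ker dh_z$. Ellipticity passes to pull-backs [F1, Lemma 3.1]. We use two forms of the Oka principle.

**Theorem A.** [F1, Theorem 2.1] *Let $h\colon Z\to X$ be a holomorphic map of a complex space onto a Stein space. Let $X_0\supset X_{\rm sing}$ be a closed subvariety such that $h$ is an elliptic submersion of manifolds over $X\setminus X_0$. Then every continuous section which is holomorphic near $X_0$ is homotopic to a holomorphic section.*

**Theorem B.** [F2, Theorems 5.4.4 and 6.2.2] *Let $X$ be a Stein space, and let $Z\to X$ be either the pull-back of an elliptic submersion or a holomorphic fiber bundle whose fiber is a complex Lie group. Every continuous section is homotopic to a holomorphic one. The homotopy can be fixed on a closed subvariety on which the section is holomorphic. It can be made small on a holomorphically convex compact set near which the section is holomorphic.*

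We also use two topological facts about a Stein space $X$ of dimension at most $n$.

- **(T1)** $X$ has the homotopy type of a CW complex of dimension at most $n$ [H].
- **(T2)** $H^i(X,\mathcal F)=0$ for $i>n$ and every sheaf $\mathcal F$ of abelian groups which is locally constant on the strata of a complex analytic stratification. This is [KS, Theorem 10.3.8], applied to the direct image under a proper injective holomorphic map $X\to\mathbb C^N$.

The paper is organized as follows. In section 2 we prove Theorem 1.1 for $SL_2$ by interpreting factorizations as broken geodesics on the sphere. In section 3 we use Theorem A to factor maps to any $G$ through the big Bruhat cell, subject to a congruence condition. Theorems 1.1 and 1.3 are deduced in section 4, and Theorem 1.2 is proved in section 5.

## 2. Proof of Theorem 1.1 for $SL_2$.

For odd $j$ put $M_j=L$ and $e_j=(1,0)^t$. For even $j$ put $M_j=U$ and $e_j=(0,1)^t$. Thus $M_{j+1}(z)$ fixes $e_j$. For $z\in\mathbb C^\ell$ and $0\le j\le\ell$ set
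$$g_j=M_1(z_1)\cdots M_j(z_j),\qquad v_j=g_je_j,\qquad p_j=[v_j]\in\mathbb P^1 .$$
With $v_{-1}=e_1$, the vectors $v_{j-1},v_j$ form a basis of $\mathbb C^2$, and $v_j=v_{j-2}+z_jv_{j-1}$. Hence $z\mapsto(p_0,\dots,p_\ell)$ is a biholomorphism of $\mathbb C^\ell$ onto the manifold of **chains**, that is, of sequences in $\mathbb P^1$ with $p_0=[e_2]$ and $p_{j-1}\neq p_j$ for all $j$. For $j\ge2$ we have $z_j=0$ exactly when $p_j=p_{j-2}$.

Fix $n\ge1$, put $\ell=n+2$, and define
$$Y=\{z\in\mathbb C^\ell: z_j\ne0\text{ for some even }j\},\qquad \pi\colon Y\to\mathbb P^1,\quad \pi(z)=p_\ell .$$
Since $Y$ is open in $(\mathbb P^1)^\ell$, the map $\pi$ is a submersion. We denote its fibers by $Y_q$. The group $U^-$ acts on $Y$, and it acts simply transitively on $\mathbb P^1\setminus\{p_0\}$. Hence $\pi$ is a trivial bundle over that set.

**2.1 Lemma.** *The submersion $\pi$ is elliptic.*

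*Proof.* For $0\le i<j\le\ell$ consider the traceless endomorphism
$$H_{ij}(z)\colon u\mapsto \det(v_i,u)v_j+\det(v_j,u)v_i .$$
The vector field it induces on $\mathbb P^1$ vanishes exactly at $p_i$ and $p_j$. Let $s_{ij}(z,t)$ be the chain obtained by applying $\exp(tH_{ij}(z))$ to $p_{i+1},\dots,p_{j-1}$ and keeping the other points.

Let $a$ be even, with $2\le a\le\ell$ and $a-1\notin\{i,j\}$. Then $s_{ij}$ preserves the condition $p_{a-2}\ne p_a$, because the two points are both kept or both transformed by the same Möbius map. Therefore $(z,t)\mapsto s_{ij}(z,z_at)$ maps $Y\times\mathbb C$ to $Y$ and preserves the fibers of $\pi$.

We claim that the derivatives of these maps at $t=0$ span the vertical space $\bigoplus_{0<k<\ell}T_{p_k}\mathbb P^1$. Choose an even $a$ with $z_a\neq0$. For $k\notin\{a-2,a\}$ the pair $(k-1,k+1)$ yields the $k$-th summand. Modulo the summand with $k=a-1$, the pair $(a-3,a)$ yields the one with $k=a-2$, and the pair $(a-2,a+1)$ yields the one with $k=a$, whenever these summands occur. The composition of all our maps is thus a dominating spray. ♠

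Identify $\mathbb P^1$ with the unit sphere, and let $\iota$ be the antipodal map. For a chain $z$, no two consecutive points of the sequence $\iota^{\ell-j}p_j$ are antipodal. Joining them by shortest arcs gives a path $\Gamma(z)$ from $[e_\ell]$ to $p_\ell$. Let $\mathcal P$ be the space of paths starting at $[e_\ell]$, and $\mathcal P_q$ the subspace of those ending at $q$. A map is **$k$-connected** if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

**2.2 Lemma.** *The map $\Gamma\colon Y_q\to\mathcal P_q$ is $n$-connected for $q\ne p_0$ and $(n-1)$-connected for $q=p_0$.*

*Proof.* Let $\Lambda^\ell_q$ be the set of all chains of length $\ell$ ending at $q$. We first show, for any $\ell\ge2$ and $q\ne p_0$, that $\Gamma\colon\Lambda_q^\ell\to\mathcal P_q$ is $(\ell-1)$-connected. By local triviality we may assume that $q\ne\iota p_0$.

For each $j\ge0$ there is exactly one geodesic from $[e_\ell]$ to $q$ with length in $(j\pi,(j+1)\pi)$. It has index $j$, and there are no other geodesics. Let $\mathcal P^a$ be the space of piecewise smooth paths in $\mathcal P_q$ of energy at most $a^2$, with the topology of [M, §16]. For $a<\ell\pi$ close to $\ell\pi$, Morse theory [M, §§16–17] shows that $\mathcal P^a\to\mathcal P_q$ is $(\ell-1)$-connected.

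Put $\eta=(\ell\pi-a)/2$. Cut each $\gamma\in\mathcal P^a$ into $\ell$ pieces of equal mass for the measure $(|\gamma'|+\eta)dt$. Every piece has length less than $\pi$, so the division points define a continuous map $\rho\colon\mathcal P^a\to\Lambda_q^\ell$. Each piece deforms linearly to the shortest arc, in normal coordinates at its initial point. Hence $\Gamma\rho$ is homotopic to the inclusion, and $\Gamma$ is surjective on $\pi_i$ for $i\le\ell-1$.

Conversely, take a compact family of chains, and parametrize their paths with constant speed. These paths lie in $\mathcal P^a$ for $a$ close to $\ell\pi$. Applying $\rho$ gives a family homotopic to the original one: slide the vertices along the path, interpolating their arc length parameters linearly, so that all gaps remain less than $\pi$. This proves injectivity on $\pi_i$ for $i<\ell-1$.

The map $z\mapsto p_{\ell-1}$ makes $\Lambda^\ell_{p_0}$ a trivial bundle over $\mathbb P^1\setminus\{p_0\}\cong\mathbb C$ with fiber $\Lambda^{\ell-1}_{q'}$, where $q'\ne p_0$. On this fiber, $\Gamma$ is the path of the shorter chain, reflected by $\iota$ and followed by a fixed arc. So $\Gamma\colon\Lambda^\ell_{p_0}\to\mathcal P_{p_0}$ is $(\ell-2)$-connected.

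Now let $\ell=n+2$. The set $\Lambda^\ell_q\setminus Y_q$ is given by $p_0=p_2=p_4=\cdots$. For $q\ne p_0$ it is empty if $\ell$ is even, and a submanifold of real codimension $n+1$ if $\ell$ is odd. For $q=p_0$ it is empty if $\ell$ is odd, and a submanifold of real codimension $n$ if $\ell$ is even. The complement of a closed submanifold of codimension $c$ has $(c-1)$-connected inclusion, and the lemma follows. ♠

Let $f\colon X\to SL_2$ be holomorphic, and let $f_t$ be a homotopy with $f_0=1$ and $f_1=f$. Take $n=d$ if $X$ is irreducible and $n=d+1$ otherwise. Put
$$p=[fe_\ell]\colon X\to\mathbb P^1,\qquad V=p^{-1}(p_0),\qquad \gamma(x)=\bigl(t\mapsto[f_t(x)e_\ell]\bigr)\in\mathcal P_{p(x)} .$$
Either $\dim V\le n-1$, or $V=X$.

**2.3 Lemma.** *If $\dim V\le n-1$, there is a continuous map $z\colon X\to Y$ with $\pi z=p$ such that $\Gamma z$ is homotopic to $\gamma$ through liftings of $p$.*

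*Proof.* By (T1) and Lemma 2.2, such a map $z$ exists on $V$. Extend its components $p_1,\dots,p_{\ell-1}$ continuously and put $p_\ell=p$. This gives a lifting $z\colon N\to Y$ on a closed regular neighborhood $N$ of $V$, in a triangulation of the pair $(X,V)$. Since $N$ deformation retracts to $V$, we may deform $\gamma$ so that $\gamma=\Gamma z$ on $N$.

Let $M$ be the closure of $X\setminus N$. Over $M$ the pull-back of $\pi$ is a fiber bundle. Form the fibration over $M$ whose fiber at $x$ is the homotopy fiber of $Y_{p(x)}\to\mathcal P_{p(x)}$ at $\gamma(x)$. Its fibers are $(n-1)$-connected by Lemma 2.2. We must extend the given section from $M\cap N$ to $M$.

If $n=1$, then $X$ is a noncompact irreducible curve. So $M$ deformation retracts to the union of $M\cap N$ and a graph, and the extension exists. If $n\ge2$, the obstructions lie in the groups
$$H^{i+1}(M,M\cap N;\mathcal L_i)=H^{i+1}(X,j_!\mathcal L_i),\qquad i\ge n .$$
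Here $\mathcal L_i$ is the local system of $i$-th homotopy groups of the fibers, and $j\colon X\setminus V\to X$ is the inclusion. These groups vanish by (T2). ♠

*Conclusion of the proof.* Suppose that $\dim V\le n-1$. By Lemma 2.1 and Theorem B, the map $z$ in Lemma 2.3 can be taken holomorphic. Then $fe_\ell=\lambda v_\ell(z)$ for a holomorphic function $\lambda\colon X\to\mathbb C^*$.

This function is null-homotopic. Indeed, $\mathcal P$ is contractible, so there is a continuous map $w\colon\mathcal P\to\mathbb C^2\setminus\{0\}$ which spans the end point of each path. We have
$$\lambda=\frac{fe_\ell}{w(\Gamma z)}\cdot\frac{w(\Gamma z)}{v_\ell(z)} .$$
The second ratio factors through $\mathbb C^\ell$. The first is homotopic to $fe_\ell/w(\gamma)$, which becomes constant when we run the homotopy $f_t$ backwards.

Since $g_\ell^{-1}f$ preserves the line $[e_\ell]$, we obtain
$$f=M_1(z_1)\cdots M_{\ell+1}(z_{\ell+1})D(\mu),\qquad D(\mu)={\rm diag}(\mu,\mu^{-1}),\quad\mu=\lambda^{\pm1}, \tag{2.1}$$
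with $z_{\ell+1}$ holomorphic. The functions $z_a$, for even $a\le\ell$, have no common zero. By Cartan's Theorem B we can write $\log\mu=\sum_a z_a\theta_a$ with $\theta_a$ holomorphic. Thus $\mu=\prod_a\mu_a$, where each $\mu_a$ is a unit in $1+z_a\mathcal O(X)$.

If instead $V=X$, take a constant $z\in Y_{p_0}$. We again get (2.1), and the same decomposition of $\mu$ exists because some $z_a$ is a nonzero constant.

In both cases, move $D(\mu_a)$ to the left until it follows the factor $U(z_a)$. This only multiplies some of the $z_j$ by units. Then apply the identity
$$U(z)D(\nu)=L(-\beta)\,U(z/\nu)\,L(\beta\nu),\qquad \nu=1+z\beta\ne0 . \tag{2.2}$$
Each $U(z_a)$ stands between two lower triangular factors, and these absorb the new ones. We are left with $\ell+1=n+3$ factors. ♠

## 3. A ramified space of factorizations.

In this section $G$ is simply connected and embedded in a matrix group. We write $f\equiv1\pmod\phi$ if $f=1+\phi S$ for a holomorphic matrix function $S$.

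Let $\Omega=U^-TU^+$ be the big cell, and let $x_\beta(t)$ be the root subgroups. For a simple root $\alpha$, let $\Delta_\alpha$ be the highest weight matrix coefficient of the corresponding fundamental representation. Then $\Omega=\{\Delta_\alpha\neq0\text{ for all }\alpha\}$. For simple $\beta$, the functions $\Delta_\alpha(x_\beta(t)g)$ and $\Delta_\alpha(gx_{-\beta}(t))$ are affine in $t$, and they are constant unless $\beta=\alpha$. The triangular decomposition of the Lie algebra $\mathfrak g$ gives a covering map
$$\kappa\colon\mathfrak g\to\Omega,\qquad\kappa(a)=\exp(a_-)\exp(a_0)\exp(a_+).$$

**3.1 Lemma.** *The map $m_\ell\colon\mathfrak g^\ell\to G$, $m_\ell(a)=\kappa(a_1)\cdots\kappa(a_\ell)$, is an elliptic submersion.*

*Proof.* Complete vector fields lift to coverings, and their flows can be composed into a spray. It therefore suffices to find finitely many complete holomorphic vector fields on $\Omega^\ell$ which span the vertical tangent spaces of the product map.

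For $1\le j<\ell$ and simple $\alpha$, let $\partial_{j,\pm\alpha}$ generate the flow
$$(\omega_j,\omega_{j+1})\mapsto\bigl(\omega_jx_{\pm\alpha}(t),\,x_{\pm\alpha}(-t)\omega_{j+1}\bigr)$$
on $G^\ell$. In the coordinates $\omega_1\cdots\omega_j$ these are left invariant fields on the first $\ell-1$ factors. Hence their iterated brackets, of length at most some $h$, span the vertical spaces. The same then holds on $\Omega^\ell$ for the nowhere vanishing multiples
$$\Delta_\alpha(\omega_{j+1})\,\partial_{j,\alpha},\qquad\Delta_\alpha(\omega_j)\,\partial_{j,-\alpha}.$$

These fields are complete on $\Omega^\ell$. Along an orbit of $\partial_{j,\alpha}$, the point $\omega_j$ stays in $\Omega$, and the only minor of $\omega_{j+1}$ which changes is $\Delta_\alpha=a+bt$, with $a\ne0$. The equation $dt/ds=a+bt$ has an entire solution, along which $\Delta_\alpha=ae^{bs}\ne0$. The other case is symmetric.

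Call these fields $\xi_1,\dots,\xi_N$. For $t\in\mathbb C^{Nh}$, let $\varphi_t$ be the composition of their flows, the whole list being repeated $h$ times. The fields $\varphi_t^*\xi_i$ are complete and vertical. Their Taylor coefficients in $t$ include all the brackets above, so their values span the vertical space at every point.

Let $k$ be the dimension of the fibers. At a given point, the fields $\varphi_{t^\nu}^*\xi_i$ ($\nu\le k$, $i\le N$) span for all $(t^1,\dots,t^k)$ outside a proper analytic set. By Baire's theorem one such tuple works at any prescribed countable set of points. Pick a point in each irreducible component of the analytic set where the fields chosen so far fail to span. Adding a tuple lowers the dimension of this set, and finitely many steps finish the proof. (This genericity argument follows [KK].) ♠

The next lemma rests on the bounded width of homotopies, due to Calder and Siegel [CS] and used similarly in [V]. We include a proof of the relative form we need.

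**3.2 Lemma.** *Given $G$ and $n$, there is an $\ell$ with the following property. Let $(X,X_0)$ be a pair of locally finite polyhedra of dimension at most $n$, and let $f\colon X\to G$ be homotopic to $1$ relative to $X_0$. Then $f=m_\ell(b)$ for a continuous map $b\colon X\to\mathfrak g^\ell$ vanishing on $X_0$.*

*Proof.* Take the Cartan decomposition $G=K\exp\mathfrak p$ adapted to $T$. The $\Delta_\alpha$ are positive on $\exp\mathfrak p$. So $\exp\colon\mathfrak p\to\Omega$ lifts through $\kappa$, taking $0$ to $0$, and we may assume that $f$ and its homotopy take values in $K$.

The loop space $\mathcal L$ of $K$ is homotopy equivalent to a CW complex with finite skeleta [M, §21]. Consequently, for every compact $C\subset\mathcal L$ there is a compact $C'\subset\mathcal L$ such that any map $(D^i,\partial D^i)\to(\mathcal L,C)$ with $i\le n$ deforms into $C'$ relative to the boundary. To obtain $C'$, take the image of a finite subcomplex containing the $n$-skeleton and the image of $C$, and add the tracks of $C$ under the homotopy supplied by the equivalence.

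The space of paths in $K$ starting at $1$ is a bundle over $K$ with fiber $\mathcal L$. Trivialize it over finitely many closed balls whose interiors cover $K$. Subdivide $X$ so that $f$ maps each simplex into one of the balls. The null-homotopy is a lifting of $f$ to this bundle. By induction on the skeleta, we deform it, relative to $X_0$, into a compact set of paths depending only on $K$ and $n$.

Such a set is equicontinuous. So, for a fixed $\ell$, the increments $\gamma(\frac{j-1}\ell)^{-1}\gamma(\frac j\ell)$ of all these paths lie in a neighborhood of $1$ on which $\kappa$ has an inverse with $\kappa^{-1}(1)=0$. Applying this inverse to the increments gives $b$. ♠

**3.3 Proposition. (Factorization with a congruence)** *Let $X$ be a Stein space of dimension at most $d$ and $\phi\in\mathcal O(X)$. Let $F\colon X\times\mathbb C\to G$ be holomorphic, with $F(\cdot,0)=1$ and $F\equiv1\pmod\phi$. Then*
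$$F(\cdot,1)=\kappa(\phi a_1)\cdots\kappa(\phi a_\ell)$$
*for holomorphic maps $a_j\colon X\to\mathfrak g$, where $\ell$ is bounded in terms of $G$ and $d$.*

*Proof.* We use induction on the number of nonempty terms in the sequence $X\supset X_{\rm sing}\supset(X_{\rm sing})_{\rm sing}\supset\cdots$. This number is at most $d+1$.

We first arrange that $F=1$ on $X_{\rm sing}\times\mathbb C$. The space $X_{\rm sing}\times\mathbb C$ has dimension at most $d$ and a shorter sequence of singular loci. Since $F(\cdot,0)=1$, we have $F\equiv1\pmod{t\phi}$. Apply the inductive hypothesis on this space to the function $t\phi$ and the map $((x,t),s)\mapsto F(x,st)$. It gives $F=\prod_j\kappa(t\phi a'_j)$ on $X_{\rm sing}\times\mathbb C$. Extend the $a_j'$ holomorphically to $X\times\mathbb C$, and replace $F$ by $\bigl(\prod_j\kappa(t\phi a_j')\bigr)^{-1}F$. The hypotheses are preserved, and it suffices to factor the new map.

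Put $f=F(\cdot,1)$ and $X_0=X_{\rm sing}\cup\{\phi=0\}$. Then $f$ is null-homotopic relative to $X_0$. Take $\ell$ from Lemma 3.2 with $n=2d$, and consider
$$Z=\{(x,a)\in X\times\mathfrak g^\ell: m_\ell(\phi(x)a)=f(x)\},\qquad h(x,a)=x .$$
Over a zero of $\phi$ the fiber of $h$ is all of $\mathfrak g^\ell$, so $h$ is in general ramified there. Over $X\setminus X_0$, multiplication by $\phi$ identifies $h$ with the pull-back of $m_\ell$ by $f$. By Lemma 3.1 it is an elliptic submersion over that set.

Near $X_0$ the map $f=1+\phi S$ is close to $1$. Extend the local inverse of $\kappa$ to a $\mathfrak g$-valued holomorphic map $\psi$ on a ball about $1$ in the space of matrices. Near $X_0$ we then have
$$\psi(f)=\phi c,\qquad c=\int_0^1d\psi_{1+s\phi S}(S)\,ds ,$$
so $(0,\dots,0,c)$ is a holomorphic section of $h$ there.

Lemma 3.2 gives a continuous $b$, vanishing on $X_0$, with $m_\ell(b)=f$. In a neighborhood of $X_0$ where all $b_j$ are small, multiply $b_1,\dots,b_{\ell-1}$ by a cut-off function vanishing near $X_0$. Recompute $b_\ell$ from the equation $m_\ell(b)=f$ by means of $\psi$. Then $b=(0,\dots,0,\phi c)$ near $X_0$. Hence $b/\phi$ on $X\setminus X_0$ and $(0,\dots,0,c)$ near $X_0$ together form a continuous section of $h$ which is holomorphic near $X_0$. Theorem A now provides a holomorphic section. ♠

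## 4. Proof of Theorems 1.1 and 1.3.

*Proof of Theorem 1.1.* A null-homotopic map lifts to a null-homotopic map into the universal covering group, so we may assume that $G$ is simply connected. Apply Theorem B on $X\times\mathbb C$, with interpolation on $X\times\{0,1\}$. This gives a holomorphic $F\colon X\times\mathbb C\to G$ with $F(\cdot,0)=1$ and $F(\cdot,1)=f$. Proposition 3.3 with $\phi=1$ expresses $f$ as a product of holomorphic maps into $U^-$, $T$ and $U^+$.

For a simple root $\alpha$, let $\mathcal E_\alpha$ be the group generated by the maps $x_{\pm\alpha}(c)$, $c\in\mathcal O(X)$. Let $\mathcal E$ be the group generated by all the $\mathcal E_\alpha$. It contains the constants, and hence all maps $x_\beta(c)$, since every root subgroup is conjugate to a simple one. So it contains all holomorphic maps into $U^\pm$. By (2.2) with $z=1$ it also contains all holomorphic maps into $T$. Thus $f\in\mathcal E$.

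It remains to count the factors, and for this we use Tavgen's argument [T]. Let $k=d+3$, or $k=d+4$ if $X$ is reducible. Let $\mathcal S$ be the set of alternating products $u_1\cdots u_k$ as in the theorem. Fix a simple root $\alpha$ and write $U^\pm=x_{\pm\alpha}(\mathbb C)N^\pm$, where $N^\pm$ are the unipotent radicals of the corresponding minimal parabolic subgroups. Both are normalized by $x_{\pm\alpha}(\mathbb C)$. Moving factors past each other, we see that $\mathcal S$ consists exactly of the products
$$\bigl(x_{-\alpha}(c_1)x_\alpha(c_2)\cdots\bigr)\,(n_1n_2\cdots n_k),$$
where the first bracket has $k$ factors and the $n_j$ are holomorphic maps into $N^-$ and $N^+$ alternately. By section 2 the first bracket runs through all of $\mathcal E_\alpha$. Therefore $\mathcal E_\alpha\mathcal S=\mathcal S$ for every $\alpha$. Since $1\in\mathcal S$, we get $\mathcal E\subset\mathcal S$. ♠

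*Proof of Theorem 1.3.* A unipotent section $u$ is null-homotopic through the sections $1+t(u-1)$. Conversely, let $A$ be a null-homotopic holomorphic section, and assume that $r\ge2$. As above, Theorem B gives a holomorphic family $A(x,t)\in SL(E_x)$, $t\in\mathbb C$, with $A(\cdot,0)=1$ and $A(\cdot,1)=A$.

Given a discrete subset of $X$, Cartan's theorems provide holomorphic bundle maps $\sigma\colon X\times\mathbb C^r\to E$ and $\theta\colon E\to X\times\mathbb C^r$ which are isomorphisms on that subset. Put $\phi=\det(\theta\sigma)$ and $\tau={\rm adj}(\theta\sigma)\,\theta$. Then $\tau\sigma=\phi\cdot1$ and $\sigma\tau=\phi\cdot1$.

Make this choice $d+1$ times. Each time, let the discrete set meet every irreducible component of $X$ and of the common zero set of the preceding functions. We obtain triples $(\sigma_j,\tau_j,\phi_j)$, $0\le j\le d$, such that each $\phi_j$ has nowhere dense zero set and the $\phi_j$ have no common zero.

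We now use Quillen's patching device [Q]. Write $1=\sum_jc_j\phi_j^3$ with $c_j\in\mathcal O(X)$, set $s_j=\sum_{i<j}c_i\phi_i^3$, and define
$$A_j(x,t)=A\bigl(x,s_j(x)\bigr)^{-1}A\bigl(x,s_j(x)+tc_j(x)\phi_j(x)^3\bigr).$$
Then $A=A_0(\cdot,1)\cdots A_d(\cdot,1)$ and $A_j(\cdot,0)=1$. Moreover, $A_j=1+\phi_j^3S_j$ with $S_j$ holomorphic. It suffices to factor each $A_j(\cdot,1)$, so we drop the index $j$ from $\sigma_j,\tau_j,\phi_j,S_j$.

The holomorphic matrix function $F=1+\phi^2\tau S\sigma$ equals $\sigma^{-1}A_j\sigma$ where $\phi\neq0$. Hence it takes values in $SL_r(\mathbb C)$, and $F(\cdot,0)=1$. By Proposition 3.3, $F(\cdot,1)$ is a product of boundedly many maps $\kappa(\phi^2a)$. Each of them is a product of two unitriangular matrices congruent to $1$ modulo $\phi^2$ and of $r-1$ diagonal $2\times2$ blocks $D(\nu)$, with $\nu=1+\phi^2\beta$. By (2.2),
$$D(\nu)=U(-\phi)\,L(-\phi\beta)\,U(\phi/\nu)\,L(\phi\beta\nu).$$
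Therefore $F(\cdot,1)=\prod_i(1+\phi N_i)$ with strictly triangular holomorphic matrices $N_i$.

The sections $1+\sigma N_i\tau$ are holomorphic on all of $X$. They are unipotent, because $(\sigma N_i\tau)^r=\phi^{r-1}\sigma N_i^r\tau=0$. Where $\phi\ne0$ they equal $\sigma(1+\phi N_i)\sigma^{-1}$, so their product is $A_j(\cdot,1)$ on that dense set, and hence everywhere. ♠

## 5. Proof of Theorem 1.2.

After merging factors and inserting identity matrices, we may assume that the $d+2$ factors alternate. Conjugation by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ interchanges $U^-$ and $U^+$, and the arguments below apply equally to the conjugate of each example. So we only consider products beginning with $L$.

For $d=1$ the constant map $D(2)$ will do, since $L(a)U(b)L(c)$ is diagonal only if it is the identity.

For $d=2$ we recall from [IK2] the argument for Cohn's matrix
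$$f(\zeta,w)=\begin{pmatrix}1+\zeta w&\zeta^2\\-w^2&1-\zeta w\end{pmatrix},\qquad(\zeta,w)\in\mathbb C^2 .$$
Suppose that $f=L(z_1)U(z_2)L(z_3)U(z_4)$ with holomorphic $z_j$. The first row gives $z_2z_3=\zeta w$, and $z_2=\zeta^2$ on the curve $\zeta w=-1$. The first equation makes $z_2$ a unit times one of $1,\zeta,w,\zeta w$. Its winding number along the loop $(e^{it},-e^{-it})$ is then $0$ or $\pm1$, which contradicts the second equation.

Now let $d\ge3$, $\ell=d+1$ and $m=\lfloor d/2\rfloor$. Put $W=\mathbb C^2\setminus\{0\}$ and $\Phi=v_\ell\colon\mathbb C^\ell\to W$. A continuous factorization of $f$ with $\ell+1$ factors gives a continuous map $z\colon X\to\mathbb C^\ell$ with $\Phi z=fe_\ell$.

Let $N\subset W$ be a point or a small ball, and let $\omega$ generate $H^3(W,N)\cong H^3(SL_2)$, with integer coefficients. Since $\mathbb C^\ell$ is contractible, $\Phi^*\omega=\delta\xi$ for a unique $\xi\in H^2(\Phi^{-1}N)$. If $fe_\ell$ maps a closed set $V\subset X$ into $N$, then
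$$\delta\bigl((z|_V)^*\xi\bigr)=(fe_\ell)^*\omega\quad\text{in }H^3(X,V). \tag{5.1}$$
We shall choose $N$ so that $\xi^m=0$, and $f$ so that (5.1) forbids this.

Let $y_1,\dots,y_m$ be the standard basis of $H^2((S^2)^m)$, and put $y=\sum y_i$. A generator of $\pi_3(SL_2)$ is a family of based loops parametrized by $S^2$. The pointwise product of $m$ such families is a family $\gamma$ of loops parametrized by $(S^2)^m$. Since $\omega$ is primitive, it pulls back under $\gamma$ to $\pm y$ times the fundamental class of the time interval.

*Odd dimension, $d=2m+1$.* Here $\ell\geq4$ is even, and we take $N=\{e_\ell\}$. The hypersurface $\{p_\ell=p_0\}$ in $\mathbb C^\ell$ is irreducible. The map $\Phi$ is nonconstant on it, since every diagonal matrix is a product of four factors by (2.2). So $\Phi^{-1}N$ has dimension $\ell-2$. It is invariant under translations in $z_1$, and hence it is the product of $\mathbb C$ and an affine variety of dimension $\ell-3=2m-1$. By (T1), $\xi^m=0$.

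Let $Q\simeq S^2$ be the smooth affine quadric surface, and set
$$X=Q^m\times\mathbb C,\qquad V=Q^m\times\{0,1,\dots,m\}.$$
The continuous map $(q,t)\mapsto\gamma(q)({\rm Re}\,t\bmod1)$ is null-homotopic and equals $1$ on $V$. Theorem B deforms it, relative to $V$, to a holomorphic map $f$.

Suppose that $z$ exists. By (5.1) the classes $u_j=z(\cdot,j)^*\xi$ satisfy $u_j=u_0\pm jy$, with a fixed sign. Writing $u_0=\sum a_iy_i$, we deduce from $u_j^m=0$ that
$$\prod_{i=1}^m(a_i\pm j)=0\qquad\text{for }j=0,1,\dots,m .$$
This is impossible for a polynomial of degree $m$ in $j$.

*Even dimension, $d=2m\ge4$.* Over a dense Zariski open subset of $W$, the morphism $\Phi$ is a topological fiber bundle [Ve] whose fibers are affine of dimension $\ell-2=2m-1$. Choose a generic $g_0\in SL_2$, and let $N$ be a small ball about $g_0e_\ell$. Then $\xi^m=0$.

Start with the parallelizable $2d$-manifold $V=(S^2)^m\times D^{2m}$. Attach $m$ handles of index three along disjoint copies of the sphere factors in $\partial V$, and add an open collar. The resulting manifold $X$ has $H^2(X)=0$. It is parallelizable because $\pi_2(SO(2d))=0$, and hence it is almost complex. It carries an exhausting Morse function with indices at most $d$ which has $V$ as a sublevel set.

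By Eliashberg's theorem ([E]; [CE, Theorem 1.5]), an almost complex manifold of real dimension $2d>4$ with such a function has a Stein structure in which an increasing reparametrization of the function is strongly plurisubharmonic. We fix such a structure. Then $V$ is holomorphically convex.

The loops $g_0\gamma$ define a homotopy near $V$. Extend it to a homotopy on $X$ starting at the constant map $g_0$. Its final map is null-homotopic and equals $g_0$ near $V$, and it pulls $\omega$ back to $\pm\delta y\in H^3(X,V)$. By Theorem B we deform it to a holomorphic map $f$, keeping it close to $g_0$ on $V$.

Suppose that $z$ exists. Since $H^2(X)=0$, the map $\delta$ is injective, and (5.1) gives $(z|_V)^*\xi=\pm y$. But $y^m\ne0$, a contradiction. ♠

*Remark.* The argument in odd dimension applies to any nontrivial $G$. Take the loops in a root subgroup $SL_2\to G$, translate them by a generic $g_0\in G$, and use a class in $H^3(G,\mathbb Q)$ which is nonzero on that subgroup. Replace $\Phi$ by the product map with $k$ alternating factors. Its fiber over $g_0$ is empty or affine of dimension $k\dim U^+-\dim G$. Hence, in dimension $2m+1$, some null-homotopic holomorphic map to $G$ requires at least $(\dim G+2m)/\dim U^+$ factors.

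## References.

[CS] A. Calder, J. Siegel: On the width of homotopies. Topology **19** (1980), 209–220.

[CE] K. Cieliebak, Y. Eliashberg: From Stein to Weinstein and back. Amer. Math. Soc., Providence, 2012.

[E] Y. Eliashberg: Topological characterization of Stein manifolds of dimension $>2$. Internat. J. Math. **1** (1990), 29–46.

[F1] F. Forstnerič: The Oka principle for multivalued sections of ramified mappings. Forum Math. **15** (2003), 309–328.

[F2] F. Forstnerič: Stein manifolds and holomorphic mappings, 2nd ed. Springer, Cham, 2017.

[Gro] M. Gromov: Oka's principle for holomorphic sections of elliptic bundles. J. Amer. Math. Soc. **2** (1989), 851–897.

[H] H. Hamm: Zum Homotopietyp Steinscher Räume. J. Reine Angew. Math. **338** (1983), 121–135.

[HKS] G. Huang, F. Kutzschebauch, J. Schott: Factorization of holomorphic matrices and Kazhdan's property (T). Bull. Sci. Math. **190** (2024).

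[HW] J. Hultgren, E. F. Wold: Unipotent factorization of vector bundle automorphisms. Internat. J. Math. **32** (2021).

[IoK] G. Ionita, F. Kutzschebauch: Holomorphic factorization of vector bundle automorphisms. Preprint, 2023.

[IK1] B. Ivarsson, F. Kutzschebauch: Holomorphic factorization of mappings into $SL_n(\mathbb C)$. Ann. of Math. **175** (2012), 45–69.

[IK2] B. Ivarsson, F. Kutzschebauch: On the number of factors in the unipotent factorization of holomorphic mappings into $SL_2(\mathbb C)$. Proc. Amer. Math. Soc. **140** (2012), 823–838.

[IKL] B. Ivarsson, F. Kutzschebauch, E. Løw: Holomorphic factorization of mappings into $Sp_4(\mathbb C)$. Anal. PDE **16** (2023), 233–277.

[KK] S. Kaliman, F. Kutzschebauch: On the present state of the Andersén–Lempert theory. In: Affine algebraic geometry, CRM Proc. Lecture Notes **54** (2011), 85–122.

[KS] M. Kashiwara, P. Schapira: Sheaves on manifolds. Springer, Berlin, 1990.

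[M] J. Milnor: Morse theory. Princeton Univ. Press, Princeton, 1963.

[Q] D. Quillen: Projective modules over polynomial rings. Invent. Math. **36** (1976), 167–171.

[Sc] J. Schott: Holomorphic factorization of mappings into the complex symplectic group. Preprint, 2022.

[T] O. I. Tavgen: Bounded generation of Chevalley groups over rings of algebraic $S$-integers. Math. USSR-Izv. **36** (1991), 101–128.

[V] L. N. Vaserstein: Reduction of a matrix depending on parameters to a diagonal form by addition operations. Proc. Amer. Math. Soc. **103** (1988), 741–746.

[Ve] J.-L. Verdier: Stratifications de Whitney et théorème de Bertini–Sard. Invent. Math. **36** (1976), 295–312.
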